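\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defin}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\supp}{supp}

\title[Hyperplane Zeros for Arbitrary Integer Matrices]
{Hyperplane Zeros for Arbitrary Integer Matrices and an Invariant
Surface of Genus Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{toral endomorphism, real analytic set, o-minimal structure,
Rajchman measure, invariant topological manifold}
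\subjclass[2020]{32C05, 37B05, 37D20, 43A40}

\begin{document}

\begin{abstract}
Lawton proved the hyperplane zeros conjecture of Lagarias and Wang,
which concerns expanding integer matrices. We show that its conclusion
holds for an integer matrix if and only if the matrix has at most one
independent eigenvector whose eigenvalue has modulus one. For every
integer matrix we describe the invariant closed sets that are real
analytic, subanalytic, or definable in an o-minimal structure. We also
show that this rigidity fails for topological manifolds: a hyperbolic
automorphism of the four dimensional torus can preserve an embedded
surface of genus two. This answers a question of Smale and Hirsch.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\NN=\{1,2,\dots\}$, $\TT^n=\RR^n/\ZZ^n$, and
$\pi:\RR^n\to\TT^n$ is the quotient map. A matrix $E$ in the set
$M_n(\ZZ)$ of all $n$ by $n$ integer matrices acts on both $\RR^n$ and
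$\TT^n$. We put
\[
 \nu(E)=\sum_{|\lambda|=1}\dim_{\CC}\ker(E-\lambda I).
\]
We call $E$ \emph{hyperbolic} if $\nu(E)=0$, and \emph{expanding} if its
spectrum lies outside the closed unit disk. A hyperbolic matrix may be
singular. A \emph{subtorus} is a closed connected subgroup $G$ of
$\TT^n$, possibly trivial, and $\fg\subseteq\RR^n$ is its Lie algebra.
We write $\cF(\TT^n)$ for the family of finite unions of translates of
subtori, and $\cF_{tor}(\TT^n)$ for the family of finite unions of
translates of subtori by torsion points. The family $\cV(\TT^n)$
consists of the zero sets of real analytic functions on $\TT^n$. The
larger family $\cS(\TT^n)$ consists of the \emph{real analytic subsets},
that is, the sets which near each point of $\TT^n$ are the zero set of a
real analytic function.

The Hyperplane Zeros Conjecture of Lagarias and Wang \cite{LW} is the
case $S\in\cV(\TT^n)$ of the following result \cite[Theorem 1.2]{Law}.

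\medskip
\noindent\emph{Lawton's Theorem.} Let $E\in M_n(\ZZ)$ be expanding. Then
every $S\in\cS(\TT^n)$ with $S\subseteq E(S)$ belongs to $\cF(\TT^n)$.

\begin{rem}
A weaker statement had been obtained by Cerveau, Conze and Raugi
\cite{CCR}. For hyperbolic automorphisms, Franks \cite{Fr2} and
Ma\~n\'e \cite{Ma2} found cosets of nontrivial subtori in every compact
invariant set that contains a $C^2$ arc, respectively a rectifiable arc.
The rigidity of their invariant $C^1$ submanifolds is due to Ma\~n\'e
\cite{Ma1} and Zeghib \cite{Ze}. Gao and Habegger \cite{GH} and Cantat,
Gao, Habegger and Xie \cite{CGHX} studied definable and analytic sets
that are invariant under large groups of automorphisms. Below there is a
single matrix, its spectrum is unrestricted, and the invariant set may
have singularities.
\end{rem}

Our first result gives the exact range of validity of Lawton's Theorem.

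\begin{thm}\label{thm:main}
Let $E\in M_n(\ZZ)$.
\begin{enumerate}
\item Every $S\in\cS(\TT^n)$ with $S\subseteq E(S)$ belongs to
$\cF(\TT^n)$ if and only if $\nu(E)\le1$.
\item Every $S\in\cS(\TT^n)$ with $S\subseteq E(S)$ belongs to
$\cF_{tor}(\TT^n)$ if and only if $\nu(E)=0$.
\end{enumerate}
Both assertions also hold with $\cV(\TT^n)$ in place of $\cS(\TT^n)$.
\end{thm}

We derive it from a structure theorem that applies to all matrices and
to a much larger class of sets. For a finite measure $\mu$ and a linear
functional $\xi$ on $\RR^n$ let
$\widehat\mu(\xi)=\int e^{2\pi i\xi(x)}\,d\mu(x)$.

\begin{defin}
Let $\mu\ne0$ be a finite positive Borel measure whose support is a
compact subset of an affine subspace $x+V$ of $\RR^n$. We say that $\mu$
is \emph{Rajchman in} $x+V$ if $\widehat\mu(\xi)\to0$ as
$\|\xi|_V\|\to\infty$. (For $V=\{0\}$ this is no condition.) A subset of
$\TT^n$ has \emph{Rajchman type} if it is a finite union of sets
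$\pi(\supp\mu)$, where each $\mu$ is Rajchman in some affine subspace.
\end{defin}

By Proposition \ref{pro:definable}, every closed set that is definable
in an o-minimal expansion of the real field has Rajchman type. This
includes all real analytic and all closed subanalytic subsets of
$\TT^n$.

\begin{defin}\label{def:elem}
A nonempty set $K\subseteq\TT^n$ is $E$-\emph{elementary} if there are a
subtorus $G$, a subspace $V\supseteq\fg$, and a compact subset $X$ of a
translate of $V$ such that
\begin{enumerate}
\item $K=\pi(X)$ and $K+G=K$,
\item $E(K)=K$, $E(G)=G$, and $E(V)=V$,
\item the map induced by $E$ on $V/\fg$ preserves an inner product.
\end{enumerate}
\end{defin}

Thus an elementary set is a compact family of cosets of one subtorus,
and $E$ permutes these cosets isometrically.

\begin{thm}\label{thm:structure}
Let $E\in M_n(\ZZ)$, and let $S\subseteq\TT^n$ have Rajchman type and
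satisfy $E(S)=S$. Then for some $p\in\NN$ the set $S$ is a finite union
of $E^p$-elementary sets. If $E$ is hyperbolic, then
$S\in\cF_{tor}(\TT^n)$.
\end{thm}

One would like to replace the regularity of $S$ by a purely topological
hypothesis. A question of Smale and Hirsch (see \cite{Hi,Ba}) asks
whether a hyperbolic toral automorphism can have an invariant set that
is homeomorphic to a compact manifold of positive dimension and is not a
finite union of translates of subtori. We show that it can.

\begin{thm}\label{thm:surface}
There is a closed orientable polyhedral surface $\Sigma$ of genus two
with the following property. For every integer $k\ge2$ the matrix
\[
 B_k=\begin{pmatrix}0&0&1&0\\0&0&0&1\\1&0&k&-2k\\0&1&2k&-k\end{pmatrix}
\]
is a hyperbolic automorphism of $\TT^4$, and there is a topological
embedding $h:\Sigma\to\TT^4$ with $B_k(h(\Sigma))=h(\Sigma)$. For each
$\theta\in(0,1)$ the map $h$ is H\"older continuous with exponent
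$\theta$ when $k$ is large. Moreover, every closed orientable surface of
genus at least two is homeomorphic to an invariant subset of some
hyperbolic automorphism of $\TT^4$.
\end{thm}

Neither the range of $\theta$ nor the dimension four can be improved;
see Remark \ref{rem:sharp}.

\begin{rem}
Using the semiconjugacy of Franks \cite{Fr1}, Fathi \cite{Fa} mapped
certain pseudo-Anosov homeomorphisms into hyperbolic toral automorphisms
by maps that are locally injective off a finite set. Barge and Kwapisz
\cite{BK} showed that such maps are injective almost everywhere unless
they factor through a branched covering, and Kenyon \cite{Ke}
constructed almost everywhere injective maps onto tori. Band \cite{Ba}
showed for a class of examples that local injectivity fails at the
singular points. Our $h$ is also a Franks semiconjugacy. What is new is
an example in which it is injective everywhere.
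\end{rem}

Section 2 shows that real analytic sets with $S\subseteq E(S)$ satisfy
the hypotheses of Theorem \ref{thm:structure}. Section 3 attaches a
subtorus to each invariant subspace and shows that averaged images of
Rajchman measures become invariant under it. Section 4 transfers this
invariance to $S$ by recurrence and proves Theorems \ref{thm:structure}
and \ref{thm:main}. Section 5, which can be read independently, proves
Theorem \ref{thm:surface}. Two lemmas of a classical kind are proved in
the appendices.

\section{Real Analytic and Definable Sets}

Fix an o-minimal expansion of the real field. A set $S\subseteq\TT^n$ is
\emph{definable} if $\pi^{-1}(S)\cap[0,1]^n$ is definable. We use the
following standard facts \cite{vdD,vdDM}.
\begin{enumerate}
\item A definable subset of $\RR^n$ is a finite disjoint union of $C^1$
cells. A $C^1$ cell of dimension $d$ is a connected definable $C^1$
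submanifold that some coordinate projection maps diffeomorphically onto
an open subset of $\RR^d$.
\item A definable subset with empty interior in a cell of dimension $d$
has dimension less than $d$. A definable subset of $\RR^d$ with empty
interior has Lebesgue measure zero.
\item In the structure $\RR_{an}$ the bounded definable sets are the
bounded subanalytic subsets of $\RR^n$, and the cells in (1) can be
chosen real analytic. Every $S\in\cS(\TT^n)$ is closed and definable in
$\RR_{an}$.
\end{enumerate}

The next lemma is classical \cite[Chapter V]{Na}, and its corollary is
\cite[Corollary 2.1]{Law} when $E$ is expanding. We include the short
proofs.

\begin{lem}\label{lem:stat}
A decreasing sequence of sets $Z_j\in\cS(\TT^n)$ is eventually constant.
\end{lem}

\begin{proof}
We show by induction on $\dim X$ that $X\cap\pi^{-1}(Z_j)$ is eventually
constant for each bounded subanalytic set $X\subset\RR^n$. The lemma is
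the case $X=[0,1]^n$. We may assume that $X$ is an analytic cell, and
that $X'=X\cap\pi^{-1}(Z_i)$ differs from $X$ for some $i$. By the
identity theorem the interior of $X'$ in $X$ is closed in $X$, so it is
empty. Hence $X'$ is empty or has smaller dimension than $X$, and the
induction hypothesis applies to $X'$.
\end{proof}

\begin{cor}\label{cor:equal}
For $E\in M_n(\ZZ)$ and $S\in\cS(\TT^n)$, the inclusion
$S\subseteq E(S)$ forces $E(S)=S$.
\end{cor}

\begin{proof}
The sets $Z_j=\bigcap_{i=0}^{j}E^{-i}(S)$ belong to $\cS(\TT^n)$ and
decrease. Every point of $S$ has a preimage in $S$, so
$E(Z_{j+1})=Z_j$. Choose $j$ with $Z_j=Z_{j+1}$ and apply $E^j$. This
gives $Z_0=Z_1$, which means that $E(S)\subseteq S$.
\end{proof}

\begin{pro}\label{pro:definable}
Every closed definable subset of $\TT^n$ has Rajchman type.
\end{pro}

\begin{proof}
We show by induction on $d=\dim X$ that the closure of a bounded
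definable set $X\subset\RR^n$ is a finite union of supports of measures
that are Rajchman in affine subspaces. For $d=0$ use point masses. Let
$d\ge1$. We may assume that $X$ is a $C^1$ cell.

For $y\in X$, the affine hull of the intersection of $X$ with a ball
about $y$ is the same for all small balls. Call it $A(y)$. We have
$\dim A(y)\ge m$ exactly when every ball about $y$ contains $m+1$
affinely independent points of $X$, so $\dim A(y)$ is a definable
function of $y$. Partition $X$ into $C^1$ cells on which it is constant.
By induction we need only treat a cell $Y$ of dimension $d$, and such a
cell is open in $X$. Since $A(y')\subseteq A(y)$ for $y'$ near $y$, the
space $A(y)$ is locally constant on $Y$. It is therefore a fixed affine
subspace $x+V$, which contains $Y$.

Let $\gamma:U\to Y$ be the inverse of the coordinate projection in fact
(1), and let $\mu$ be the image under $\gamma$ of Lebesgue measure on
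the bounded open set $U$. Then $\supp\mu=\overline Y$. Suppose that
$\xi|_V\neq0$. The definable set on which $\nabla(\xi\circ\gamma)$
vanishes has empty interior, for otherwise $\xi$ would be constant on a
nonempty open subset of $Y$ and hence on $x+V$. So this set has measure
zero, and Lemma \ref{lem:osc} shows that $\mu$ is Rajchman in $x+V$.
\end{proof}

\section{Asymptotic Fourier Coefficients}

We begin with a well known property of Rajchman measures.

\begin{lem}\label{lem:restrict}
Let $\mu$ be Rajchman in $A=x+V$. The restriction of $\mu$ to a Borel
set of positive measure is Rajchman in $A$. Every proper affine subspace
of $A$ has measure zero.
\end{lem}

\begin{proof}
Multiplying $\mu$ by a character translates $\widehat\mu$, and
trigonometric polynomials are dense in $L^1(\mu)$. This gives the first
assertion. If $A'$ is a proper affine subspace of $A$, choose $\xi$
constant on $A'$ with $\xi|_V\ne0$. Then
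$|\widehat{\mu|_{A'}}(t\xi)|=\mu(A')$ for all real $t$, so $\mu(A')=0$.
\end{proof}

Call $E\in M_n(\ZZ)$ \emph{nondegenerate} if its nonzero eigenvalues
generate a torsion free subgroup of $\CC^*$. The torsion subgroup of a
finitely generated abelian group is finite, so every $E$ has a
nondegenerate power. If $T$ is a continuous self-map of a compact metric
space and $\sigma$ is a finite measure on that space, a
\emph{Ces\`aro limit} of $\sigma$ under $T$ is a weak limit point, as
$N\to\infty$, of $N^{-1}\sum_{j=0}^{N-1}T^j_*\sigma$. Such limits always
exist.

\begin{pro}\label{pro:G}
Let $E$ be nondegenerate and let $V\subseteq\RR^n$ be a subspace with
$E(V)=V$. There is a subtorus $G$ with $E(G)=G$ such that:
\begin{enumerate}
\item the maps induced on $(V+\fg)/\fg$ by $E^j$, $j\ge0$, are uniformly
bounded;
\item if $\mu$ is Rajchman in a translate of $V$, then every Ces\`aro
limit of $\pi_*\mu$ under $E$ is invariant under translation by $G$.
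\end{enumerate}
\end{pro}

\begin{proof}
Identify the characters of $\TT^n$ with integer row vectors, and let
\[
 L=\Big\{\chi\in\ZZ^n:\ \sup_{j\ge0}\|(\chi E^j)|_V\|<\infty\Big\}.
\]
This is a subgroup, and $\ZZ^n/L$ is torsion free. Hence the common
kernel $G$ of the characters in $L$ is a subtorus whose dual group is
$\ZZ^n/L$. We have $\chi\in L$ if and only if $\chi E\in L$. So $E$ maps
$G$ into $G$, and the dual of $E|_G$ is injective. Therefore $E(G)=G$.
Assertion (1) holds because $L$ spans the dual space of $\RR^n/\fg$.

The Fourier coefficient of $E^j_*\pi_*\mu$ at $\chi$ is
$\widehat\mu(\chi E^j)$. Let $\chi\notin L$. By Lemma \ref{lem:density},
for every $C$ the set of $j$ with $\|(\chi E^j)|_V\|\le C$ has density
zero. Since $\mu$ is Rajchman, it follows that
$N^{-1}\sum_{j<N}\widehat\mu(\chi E^j)\to0$. Thus the Fourier
coefficients of a Ces\`aro limit vanish outside $L$, which is assertion
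(2).
\end{proof}

\section{Recurrence and Invariance under Subtori}

\begin{lem}\label{lem:isometry}
Let $T$ be an isometry of a metric space onto itself, and let $Y$ be a
compact set with $Y\subseteq T(Y)$. Then $T(Y)=Y$. If $\sigma$ is a
finite positive measure on $Y$, the support of every Ces\`aro limit of
$\sigma$ under $T$ contains $\supp\sigma$.
\end{lem}

\begin{proof}
The map $T^{-1}$ sends $Y$ isometrically into itself, hence onto itself
by compactness. So $T|_Y$ belongs to the compact group of isometries of
$Y$. Given $\epsilon>0$, the set of $j\geq 0$ for which $T^j$ moves
every point of $Y$ by less than $\epsilon$ therefore has lower density
$\delta>0$. Let $y\in\supp\sigma$. A Ces\`aro limit gives the closed
ball of radius $2\epsilon$ about $y$ at least $\delta$ times the
$\sigma$-measure of the ball of radius $\epsilon$ about $y$, and this is
positive.
\end{proof}

In the next proof, the device of passing to the quotient of $V$ by its
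largest rational subspace is taken from \cite[Proposition 4.1]{Law}.

\begin{pro}\label{pro:elem}
Let $E$ be nondegenerate and let $S\subseteq\TT^n$ be closed with
$E(S)\subseteq S$. Let $\mu$ be Rajchman in $x+V$, where $E(V)=V$, and
suppose that $Z=\pi(\supp\mu)$ satisfies $Z\subseteq S$ and
$Z\subseteq E(Z)$. If $G$ is the subtorus of Proposition \ref{pro:G},
then $Z+G$ is an $E$-elementary subset of $S$.
\end{pro}

\begin{proof}
The sets $F=\pi(x+V)$ and $E(F)$ are cosets of $\pi(V)$ and both contain
$Z$, so $E(F)=F$. Let $q:\TT^n\to\TT^n/G$ be the quotient map, let
$W=(V+\fg)/\fg$, and let $\Omega$ be the intersection of $W$ with the
lattice $(\ZZ^n+\fg)/\fg$. Then $E$ acts invertibly on $W$, and
$E(\Omega)\subseteq\Omega$. The map $v\mapsto q(\pi(x+v))$ induces a
continuous bijection $W/\Omega\to q(F)$. Under this bijection the action
of $E$ on $q(F)$ becomes an affine map $T(w)=Ew+b$, and $q(Z)$
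corresponds to a compact set $Y\subseteq W/\Omega$, namely the image of
$\supp\mu-x$. We have $Y\subseteq T(Y)$.

We claim that $E$ preserves an inner product on $W$. Let $W_0$ be the
span of $\Omega$. Then $E(W_0)=W_0$, and the determinant of $E$ on $W_0$
is a nonzero integer. Let $D$ be the image of $Y-Y$ in the vector space
$W/W_0$. It is compact, it spans $W/W_0$ by Lemma \ref{lem:restrict},
and $E^{-1}(D)\subseteq D$. So the negative powers of $E$ on $W/W_0$ are
bounded, and the determinant of $E$ on $W/W_0$ has modulus at least one.
Consequently $|\det E|_W|\ge1$. On the other hand, the positive powers
of $E|_W$ are bounded by Proposition \ref{pro:G}. It follows that all
eigenvalues of $E|_W$ have modulus one and that $E|_W$ is
diagonalizable over $\CC$. This proves the claim.

In particular $|\det E|_{W_0}|=1$, so $E(\Omega)=\Omega$, and $T$ is an
isometry of $W/\Omega$ onto itself for the quotient metric. Lemma
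\ref{lem:isometry} gives $T(Y)=Y$. Since $E(G)=G$, we get $E(Z+G)=Z+G$.
Choose a compact set $C\subset\fg$ with $\pi(C)=G$. Then $Z+G$ satisfies
Definition \ref{def:elem} with the subspace $V+\fg$ and the compact set
$\supp\mu+C$.

It remains to prove that $Z+G\subseteq S$. Let $\sigma$ be a Ces\`aro
limit of $\pi_*\mu$ under $E$. Its support lies in $S$, and by
Proposition \ref{pro:G} it is a union of cosets of $G$. The measure
$q_*\sigma$ is a Ces\`aro limit of $q_*\pi_*\mu$, whose support is
$q(Z)$. As $Y\to q(Z)$ is a homeomorphism, Lemma \ref{lem:isometry}
shows that $q(Z)\subseteq\supp q_*\sigma=q(\supp\sigma)$. Hence
$Z+G\subseteq\supp\sigma\subseteq S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Write $S=\bigcup_{k=1}^r\pi(\supp\mu_k)$, where $\mu_k$ is Rajchman in
$A_k=x_k+V_k$, and put $F_k=\pi(A_k)$. An affine space is not a
countable union of proper affine subspaces, so $F_k=F_l$ implies that
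$A_k$ is an integer translate of $A_l$. In that case we translate one of
the two measures and add it to the other. We may thus assume that the
sets $F_k$ are distinct.

An $E$-elementary set is $E^p$-elementary for every $p\in\NN$, so we may
replace $E$ by a power finitely many times. Suppose that $S'$ is a
finite union of $E$-elementary subsets of $S$; initially $S'$ is empty.
Let $I$ be the set of $k$ with $\pi(\supp\mu_k)\not\subseteq S'$. It
suffices to show that if $I$ is nonempty then, after passing to a power
of $E$, we can enlarge $S'$ so as to make $I$ smaller.

For $k\in I$ let $\mu_k'$ be the restriction of $\mu_k$ to the open set
$\pi^{-1}(\TT^n\setminus S')$. It is nonzero, so it is Rajchman in $A_k$
by Lemma \ref{lem:restrict}. Put $Z_k=\pi(\supp\mu_k')$. The set
$R=\bigcup_{k\in I}Z_k$ is the closure of $S\setminus S'$. From $E(S)=S$
and $E(S')=S'$ we obtain $S\setminus S'\subseteq E(S\setminus S')$, and
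therefore $R\subseteq E(R)$.

Let $I_0$ consist of those $k\in I$ for which $\dim V_k$ is largest, and
let $k\in I_0$. The support of $\mu_k'$ is covered by the countably many
sets
\[
 E(\supp\mu_l')+z,\qquad l\in I,\ z\in\ZZ^n.
\]
By Lemma \ref{lem:restrict} such a set has $\mu_k'$-measure zero unless
$E(A_l)+z\supseteq A_k$. If this inclusion holds, comparison of
dimensions gives $l\in I_0$, $E(V_l)=V_k$, and $E(F_l)=F_k$. So each
member of the finite family $\{F_k:k\in I_0\}$ is the image of a member,
and hence $E$ permutes the family. In particular $l$ is determined by
$k$. The closed set $\pi^{-1}(E(Z_l))$ then has full $\mu_k'$-measure,
so $Z_k\subseteq E(Z_l)$.

Replace $E$ by a nondegenerate power for which this permutation is
trivial, and fix $k\in I_0$. Now $E(V_k)=V_k$ and $Z_k\subseteq E(Z_k)$.
By Proposition \ref{pro:elem} the set $Z_k$ lies in an $E$-elementary
subset of $S$. Since $\pi(\supp\mu_k)\subseteq S'\cup Z_k$, adjoining
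that subset to $S'$ removes $k$ from $I$. This proves the first
assertion.

Finally let $E$ be hyperbolic and let $K$ be $E^p$-elementary. The
eigenvalues of $E^p$ on $V/\fg$ have modulus one, so $V=\fg$ and $K$ is
a coset $y+G$. The image of $y$ in $\TT^n/G$ lies in the kernel of the
map induced by $E^p-I$, which is finite. Thus $my\in G$ for some
$m\in\NN$. Choose $g\in G$ with $mg=my$. Then $y-g$ is a torsion point
of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S\in\cS(\TT^n)$ satisfy $S\subseteq E(S)$. By Corollary
\ref{cor:equal} and Proposition \ref{pro:definable}, Theorem
\ref{thm:structure} applies to $S$. If $\nu(E)=0$ it gives
$S\in\cF_{tor}(\TT^n)$.

Suppose that $\nu(E)=1$. Then $E$ has just one eigenvalue of modulus
one, this eigenvalue is $1$ or $-1$, and it has one Jordan block. Write
$S$ as a finite union of $E^p$-elementary sets with $p$ even, and let
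$K$, $G$, $V$ be as in Definition \ref{def:elem} for one of them. It is
enough to find a member of $\cF(\TT^n)$ that lies between $K$ and $S$,
so we may assume that $K$ contains infinitely many cosets of $G$. Then
$V\ne\fg$. The map $E^p$ is the identity on $V/\fg$, being orthogonal
with sole eigenvalue $1$. The cokernel of $E^p-I$ on $\RR^n$ has
dimension one. Hence on $\RR^n/\fg$ its cokernel, and so also its
kernel, has dimension at most one. This kernel is therefore $V/\fg$, and
it is rational. So $V=\fg+\RR v$ for some $v\in\ZZ^n$, and the coset $F$
of $\pi(V)$ that contains $K$ is a translate of a subtorus. For $y\in F$
the circle $y+\pi(\RR v)$ meets every coset of $G$ in $F$. It thus meets
the real analytic set $S$ in infinitely many points, so it lies in $S$.
We conclude that $K\subseteq F\subseteq S$, as required.

For the converse assertions we give examples in $\cV(\TT^n)$. If
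$\nu(E)=1$, choose $v\ne0$ with $Ev=\pm v$ and $t\in\RR$ such that
$\pi(tv)$ is not a torsion point. The set $\{\pm\pi(tv)\}$ is invariant
and is not in $\cF_{tor}(\TT^n)$. If $\nu(E)\ge2$, then $E$ has either a
nonreal eigenvalue of modulus one or two independent real eigenvectors
with eigenvalues in $\{1,-1\}$. In both cases $E$ preserves a plane in
$\RR^n$ and an inner product on it. The image $S$ in $\TT^n$ of a small
circle about $0$ in this plane satisfies $E(S)=S$. It is infinite and
contains no translate of a nontrivial subtorus, so $S\notin\cF(\TT^n)$.
Both examples are compact real analytic submanifolds of
$\TT^n\subset\RR^{2n}$. They belong to $\cV(\TT^n)$ by Cartan's theorem
\cite{Ca} that a closed real analytic submanifold of a Euclidean space
is the zero set of a globally defined real analytic function.
\end{proof}

\section{Construction of an Invariant Surface}

Fix $k\ge2$ and put
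\[
 \omega=e^{2\pi i/3},\qquad \Lambda=i\sqrt3\,\ZZ[\omega],\qquad
 P=\CC/\Lambda,\qquad \kappa=ik\sqrt3 .
\]
Note that $1\equiv\omega\equiv\omega^2$ modulo $\Lambda$. Since
$\kappa\Lambda\subseteq\Lambda$, the formula
\[
 B(u,v)=(v,\,u+\kappa v)
\]
defines an automorphism of the four dimensional torus $P\times P$. As
$i\sqrt3=1+2\omega$, its matrix with respect to the basis $i\sqrt3$,
$i\sqrt3\,\omega$ of $\Lambda$ is $B_k$. Each eigenvalue $t$ of $B_k$
satisfies $t-t^{-1}=\pm\kappa$. Since $|\kappa|>2$, the automorphism is
hyperbolic.

For $j\in\ZZ/3\ZZ$ let $I_j$ be the image in $P$ of the segment
$\{y\omega^j:0\le y\le1\}$. The union $\Gamma=I_0\cup I_1\cup I_2$ is a
graph with two vertices, $0$ and $1$, joined by three edges. Its
preimage $\widetilde\Gamma\subset\CC$ is the regular hexagonal grid with
edges of length one. Disjoint closed edges of this grid are at distance
at least one from each other. Define $\beta:\Gamma\to[0,1]$ by
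$\beta(y\omega^j)=y$, and let
\[
 \Sigma=\bigcup_{l\ne j}I_l\times I_j\ \subset\ P\times P .
\]

\begin{lem}
$\Sigma$ is a closed connected orientable surface of genus two.
\end{lem}

\begin{proof}
The complex $\Sigma$ has $4$ vertices, $12$ edges and $6$ squares. Each
edge lies in exactly two squares. The link of each vertex is the
complete bipartite graph $K_{3,3}$ with a perfect matching removed,
which is a hexagon. Every square contains the vertex $(0,0)$. So
$\Sigma$ is a closed connected surface with Euler characteristic $-2$.
It is orientable because the chain $\sum_j(I_{j+1}-I_{j-1})\times I_j$
is a cycle.
\end{proof}

Let $s(x)$ be the distance from $x\in\RR$ to $2\ZZ$, and define
$c_j:\RR/2\ZZ\to P$ by
\begin{equation}\label{eq:c}
 c_j(x)=\tfrac12\,\omega^j\big(i\sqrt3\,x-s(x)\big).
\end{equation}
Then $c_j(x)=x\omega^{j+1}$ and $c_j(-x)=x\omega^{j-1}$ for
$0\le x\le1$. So $c_j$ parameterizes the circle $I_{j+1}\cup I_{j-1}$,
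and $\beta(c_j(x))=s(x)$. The surface $\Sigma$ is the union of the three
annuli
\[
 \Sigma_j=\{(c_j(x),\,y\omega^j):\ x\in\RR/2\ZZ,\ 0\le y\le1\},
\]
which meet only along their boundaries. Define $f:\Sigma\to\Sigma$ by
\[
 f\big(c_j(x),\,y\omega^j\big)=\big(y\omega^j,\,c_j(x+2ky)\big).
\]
This map first twists each annulus by $(x,y)\mapsto(x+2ky,y)$, which
fixes the boundary pointwise, and then interchanges the two factors of
$P\times P$. Hence $f$ is a homeomorphism. Its square is a product of
two multitwists, as in Thurston's construction \cite{Th}.

From now on $u,v:\Sigma\to\Gamma$ denote the two coordinate functions,
so that $v=u\circ f$. Put
$\Delta=\beta\circ u\circ f^2-\beta\circ u$ and
\begin{equation}\label{eq:psi}
 \psi(z)=-\tfrac12\,\Delta(z)\,\omega^j\qquad
 \text{whenever } v(z)\in I_j .
\end{equation}
If $v(z)$ is a vertex, then $f(z)=(v(z),u(z))$ and $\Delta(z)=0$. So
$\psi:\Sigma\to\CC$ is well defined and continuous, and
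$|\psi|\le\frac12$. Applying \eqref{eq:c} on each annulus gives the
following identity between maps into $P$:
\begin{equation}\label{eq:approx}
 u\circ f^2=u+\kappa\,(u\circ f)+\psi .
\end{equation}
The next lemma removes the error $\psi$. It is the construction of
Franks \cite{Fr1} in our setting.

\begin{lem}\label{lem:phi}
There is a continuous function $\phi:\Sigma\to\CC$ with
$\sup|\phi|<\frac12$ and
\begin{equation}\label{eq:phi}
 \kappa\,(\phi\circ f)=\phi\circ f^2-\phi+\psi .
\end{equation}
If $U=u+\phi:\Sigma\to P$ and $h=(U,\,U\circ f)$, then
$h\circ f=B\circ h$. If $0<\theta<1$ and $2(2k+1)^\theta<k\sqrt3$, then
$h$ is H\"older continuous with exponent $\theta$.
\end{lem}

\begin{proof}
Equation \eqref{eq:phi} says that $\phi$ is a fixed point of the map
\[
 \phi\longmapsto
 \kappa^{-1}\big(\phi\circ f-\phi\circ f^{-1}+\psi\circ f^{-1}\big).
\]
On the space of continuous functions with the supremum norm this is a
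contraction with ratio at most $2/|\kappa|$. Its fixed point satisfies
$(|\kappa|-2)\sup|\phi|\le\frac12$. Since $|\kappa|\ge2\sqrt3>3$, we get
$\sup|\phi|<\frac12$. Equations \eqref{eq:approx} and \eqref{eq:phi}
give $U\circ f^2=U+\kappa\,(U\circ f)$, that is, $h\circ f=B\circ h$.

Give $\Sigma$ the path metric defined by its six unit squares. Then $f$
and $f^{-1}$ have Lipschitz constant at most $2k+1$, and $\psi$ is
Lipschitz. On the Banach space of H\"older functions of exponent
$\theta$, the map above therefore has Lipschitz constant at most
$2(2k+1)^\theta/|\kappa|$. When this is less than one, the fixed point
lies in that space.
\end{proof}

\begin{pro}\label{pro:inj}
The map $h$ is injective.
\end{pro}

\begin{proof}
Suppose that $h(z)=h(z')$. For $m\in\ZZ$ let $z_m=f^m(z)$ and
$z_m'=f^m(z')$. Since $B$ is invertible and $h\circ f=B\circ h$, we have
$U(z_m)=U(z_m')$ for all $m\in\ZZ$. So the complex numbers
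\[
 d_m=\phi(z_m')-\phi(z_m)
\]
satisfy $|d_m|<1$ and $u(z_m)-u(z_m')\equiv d_m$ modulo $\Lambda$.
Choose lifts $a_m,a_m'\in\widetilde\Gamma$ of $u(z_m),u(z_m')$ with
$a_m-a_m'=d_m$. Since $|d_m|<1$, these two points lie on one closed edge
or on two closed edges with a common vertex. Let $\rho_m$ be their
distance in the path metric of $\widetilde\Gamma$, and let
$\rho=\sup_m\rho_m\le2$. Both $|d_m|$ and
$|\beta(u(z_m))-\beta(u(z_m'))|$ are at most $\rho_m$. Therefore
\begin{equation}\label{eq:bounds}
 |d_{m+2}-d_m|\le2\rho,\qquad |\Delta(z_m)-\Delta(z_m')|\le2\rho .
\end{equation}

Fix $m$. The points $a_{m+1}$ and $a_{m+1}'$ are lifts of $v(z_m)$ and
$v(z_m')$. Choose equal or adjacent edges that contain them, and let
$I_j$ and $I_l$ be the images of these edges. By \eqref{eq:psi} and
\eqref{eq:phi},
\begin{equation}\label{eq:key}
 \kappa\,d_{m+1}=d_{m+2}-d_m
 +\tfrac12\big(\Delta(z_m)\,\omega^j-\Delta(z_m')\,\omega^l\big).
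\end{equation}

Suppose first that the two edges are equal. Then $l=j$ and
$d_{m+1}=\pm\rho_{m+1}\omega^j$. Divide \eqref{eq:key} by $\omega^j$ and
take imaginary parts. The last term disappears, and \eqref{eq:bounds}
gives
\[
 k\sqrt3\,\rho_{m+1}\le2\rho .
\]

Suppose next that the edges are distinct, with common vertex $a$. Then
$l\ne j$, and
\[
 a_{m+1}=a+\tau\omega^j,\qquad a_{m+1}'=a+\tau'\omega^l .
\]
Here $\tau,\tau'\in[0,1]$ if $a\in\Lambda$, and $\tau,\tau'\in[-1,0]$ if
$a\in1+\Lambda$. In either case $\rho_{m+1}=|\tau+\tau'|$. The number
$\eta=\omega^j+\omega^l$ has modulus one, and
$\omega^j/\eta=e^{\pm i\pi/3}$ while $\omega^l/\eta=e^{\mp i\pi/3}$.
Divide \eqref{eq:key} by $\eta$ and take real parts. The left side
becomes
\[
 \operatorname{Re}\Big(ik\sqrt3\,\big(\tau e^{\pm i\pi/3}
 -\tau'e^{\mp i\pi/3}\big)\Big)=\mp\tfrac32\,k\,(\tau+\tau'),
\]
and the last term on the right becomes
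$\frac14(\Delta(z_m)-\Delta(z_m'))$. Now \eqref{eq:bounds} gives
\[
 \tfrac32\,k\,\rho_{m+1}\le2\rho+\tfrac12\rho .
\]

Since $k\ge2$, in both cases $\rho_{m+1}\le\frac56\rho$. This holds for
every $m\in\ZZ$, so $\rho=0$. In particular $u(z)=u(z')$ and
$v(z)=v(z')$, which means that $z=z'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Since $\Sigma$ is compact, Proposition \ref{pro:inj} shows that $h$ is
an embedding, and $B(h(\Sigma))=h(f(\Sigma))=h(\Sigma)$. For fixed
$\theta<1$ the inequality in Lemma \ref{lem:phi} holds for all large
$k$.

Now let $g\ge2$. The loops $x\mapsto(c_j(x),0)$ and
$x\mapsto(0,c_j(x))$ lie in $\Sigma$. They represent the elements
$(i\sqrt3\,\omega^j,0)$ and $(0,i\sqrt3\,\omega^j)$, which generate the
fundamental group $\Lambda^2$ of $P\times P$. As $h$ is homotopic to the
inclusion, it is surjective on fundamental groups. Choose a subgroup
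$\Lambda'\subseteq\Lambda^2$ of index $g-1$. There are only finitely
many subgroups of this index, so some power $B^p$ preserves $\Lambda'$
and defines a hyperbolic automorphism of the torus $\CC^2/\Lambda'$. The
preimage of $h(\Sigma)$ in this torus is invariant under $B^p$. It is a
connected covering of $h(\Sigma)$ of degree $g-1$, so it is a closed
orientable surface of genus $g$.
\end{proof}

\begin{rem}\label{rem:sharp}
Ma\~n\'e \cite{Ma2} proved that, for a hyperbolic toral automorphism,
the orbit closure of a nonconstant rectifiable path contains a coset of
a nontrivial subtorus that is invariant under some power. Such a
subtorus has dimension at least two. By invariance of domain, a closed
connected invariant surface that contains such a path is a torus. So the
exponent $\theta=1$ is impossible in Theorem \ref{thm:surface}. Also, a
hyperbolic automorphism of $\TT^n$ has no compact invariant set of
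dimension $n-1$ \cite{Hi}, so $\TT^4$ cannot be replaced by $\TT^3$.
\end{rem}

\appendix

\section{An Oscillatory Integral}

\begin{lem}\label{lem:osc}
Let $U\subset\RR^d$ be bounded and open, and let $\gamma:U\to x+V$ be a
$C^1$ map. Suppose that $\nabla(\xi\circ\gamma)\ne0$ almost everywhere
whenever $\xi|_V\ne0$. Then $\int_Ue^{2\pi i\xi(\gamma(t))}\,dt\to0$ as
$\|\xi|_V\|\to\infty$.
\end{lem}

\begin{proof}
We may take $x=0$. By compactness of the unit sphere of the dual of $V$,
it suffices to treat a sequence of functionals $r_m\xi_m$ on $V$ with
$r_m\to\infty$ and $\xi_m\to\xi\neq0$. Put $g_m=\xi_m\circ\gamma$ and
$g=\xi\circ\gamma$, and let $\epsilon>0$. The open set where
$\nabla g\ne0$ has full measure in $U$. Cutting off the vector field
$\nabla g/|\nabla g|^2$ inside this set and smoothing it, we obtain a
smooth vector field $w$ with compact support in $U$ and
$\int_U|1-w\cdot\nabla g|<\epsilon$. For large $m$ the same inequality
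holds with $g_m$ in place of $g$. Integration by parts gives
\[
 \int_U(w\cdot\nabla g_m)\,e^{2\pi ir_mg_m}
 =-\frac1{2\pi ir_m}\int_U(\operatorname{div}w)\,e^{2\pi ir_mg_m}
 \longrightarrow0 .
\]
Hence $\limsup_m|\int_Ue^{2\pi ir_mg_m}|\le\epsilon$.
\end{proof}

\section{Growth of Linear Recurrences}

\begin{lem}\label{lem:density}
Let $E$ be nondegenerate, let $V\subseteq\RR^n$ be a subspace, and let
$\xi$ be a linear functional for which the sequence $\|(\xi E^j)|_V\|$
is unbounded. Then for every $C$ the set of $j\ge0$ with
$\|(\xi E^j)|_V\|\le C$ has density zero.
\end{lem}

\begin{proof}
Choose a unit vector $v\in V$ for which $a_j=\xi(E^jv)$ is unbounded.
For $j\ge n$ we have $a_j=\sum_\lambda P_\lambda(j)\lambda^j$, where
$\lambda$ runs over the distinct nonzero eigenvalues of $E$ and the
$P_\lambda$ are polynomials. Among the $\lambda$ with $P_\lambda\ne0$
take those of largest modulus, and among these let
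$\lambda_1,\dots,\lambda_r$ be the ones for which $P_\lambda$ has the
largest degree $m$. Then
\[
 a_j=j^m\lambda_1^j\,\big(Q(w^j)+o(1)\big),
\]
where $w=(\lambda_l/\lambda_1)_{l=1}^r$ and $Q(z)=\sum_lb_lz_l$ with all
$b_l\ne0$. Since $a_j$ is unbounded, $j^m|\lambda_1|^j\to\infty$.

Let $H$ be the compact subgroup of $(\CC^*)^r$ generated by $w$.
Evaluation at $w$ identifies the dual of $H$ with the multiplicative
group generated by the numbers $\lambda_l/\lambda_1$, which is torsion
free. So $H$ is a torus, possibly trivial, and $z_1,\dots,z_r$ restrict
to distinct characters of $H$. Thus $Q|_H$ is a nonzero trigonometric
polynomial, and its zero set has Haar measure zero. The sequence $w^j$
is equidistributed in $H$. Hence the upper density of
$\{j:|Q(w^j)|\le\epsilon\}$ is at most the Haar measure of
$\{z\in H:|Q(z)|\le\epsilon\}$, which tends to zero with $\epsilon$.
Along the remaining $j$ we have $|a_j|\to\infty$, and the lemma follows.
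\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} G. Band, \emph{Identifying points of a pseudo-Anosov
homeomorphism}, Fund. Math. 180 (2003), 185--198.

\bibitem{BK} M. Barge and J. Kwapisz, \emph{Hyperbolic pseudo-Anosov
maps almost everywhere embed into a toral automorphism}, Ergodic Theory
Dynam. Systems 30 (2010), 961--972.

\bibitem{CGHX} S. Cantat, Z. Gao, P. Habegger and J. Xie, \emph{The
geometric Bogomolov conjecture}, Duke Math. J. 170 (2021), 247--277.

\bibitem{Ca} H. Cartan, \emph{Vari\'et\'es analytiques r\'eelles et
vari\'et\'es analytiques complexes}, Bull. Soc. Math. France 85 (1957),
77--99.

\bibitem{CCR} D. Cerveau, J.-P. Conze and A. Raugi, \emph{Ensembles
invariants pour un op\'erateur de transfert dans $\RR^d$}, Bol. Soc.
Brasil. Mat. 27 (1996), 161--186.

\bibitem{vdD} L. van den Dries, \emph{Tame Topology and O-minimal
Structures}, Cambridge University Press, 1998.

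\bibitem{vdDM} L. van den Dries and C. Miller, \emph{Geometric
categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.

\bibitem{Fa} A. Fathi, \emph{Some compact invariant sets for hyperbolic
linear automorphisms of torii}, Ergodic Theory Dynam. Systems 8 (1988),
191--204.

\bibitem{Fr1} J. Franks, \emph{Anosov diffeomorphisms}, Global Analysis,
Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 61--93.

\bibitem{Fr2} J. Franks, \emph{Invariant sets of hyperbolic toral
automorphisms}, Amer. J. Math. 99 (1977), 1089--1095.

\bibitem{GH} Z. Gao and P. Habegger, \emph{Heights in families of
abelian varieties and the geometric Bogomolov conjecture}, Ann. of Math.
189 (2019), 527--604.

\bibitem{Hi} M. W. Hirsch, \emph{On invariant subsets of hyperbolic
sets}, Essays on Topology and Related Topics, Springer, 1970, 126--135.

\bibitem{Ke} R. Kenyon, \emph{Pseudo-Anosov mappings and toral
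automorphisms}, arXiv:1912.09385.

\bibitem{LW} J. C. Lagarias and Y. Wang, \emph{Integral self-affine
tiles in $\RR^n$. II: Lattice tilings}, J. Fourier Anal. Appl. 3 (1997),
83--102.

\bibitem{Law} W. Lawton, \emph{Proof of the hyperplane zeros conjecture
of Lagarias and Wang}, arXiv:math/0703249.

\bibitem{Ma1} R. Ma\~n\'e, \emph{Invariant sets of Anosov's
diffeomorphisms}, Invent. Math. 46 (1978), 147--152.

\bibitem{Ma2} R. Ma\~n\'e, \emph{Orbits of paths under hyperbolic toral
automorphisms}, Proc. Amer. Math. Soc. 73 (1979), 121--125.

\bibitem{Na} R. Narasimhan, \emph{Introduction to the Theory of Analytic
Spaces}, Lecture Notes in Math. 25, Springer, 1966.

\bibitem{Th} W. P. Thurston, \emph{On the geometry and dynamics of
diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988),
417--431.

\bibitem{Ze} A. Zeghib, \emph{Sur une notion d'autonomie de syst\`emes
dynamiques, appliqu\'ee aux ensembles invariants des flots d'Anosov
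alg\'ebriques}, Ergodic Theory Dynam. Systems 15 (1995), 175--207.

\end{thebibliography}

\end{document}
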